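\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\bo}{\partial M}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\i}{\mathrm{i}}
\newcommand{\ds}{\mathrm{d}^{\mathrm s}}
\DeclareMathOperator{\supp}{supp}

\title[Scattering rigidity at conformal infinity]{Scattering rigidity for asymptotically hyperbolic\\ and anti-de Sitter metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
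We prove that a smooth asymptotically hyperbolic metric in dimension $n\ge3$ is determined near infinity, up to a diffeomorphism fixing the boundary, by the scattering relation of its geodesic Hamiltonian. Only short geodesics near one boundary point are used. The same holds for smooth, time-dependent, asymptotically anti-de Sitter spacetimes of dimension $n\ge4$, with spacelike geodesics as data. We deduce global scattering rigidity for asymptotically hyperbolic manifolds with a convex foliation, in particular for the simply connected ones of non-positive curvature. The main tool is a Carleman estimate at infinity for the X-ray transform of symmetric two-tensors, proved by a blow-up argument.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about recovering a conformally compact metric from the way its geodesics enter and leave through the boundary at infinity. Our starting point is the work of Eptaminitakis and Stefanov \cite{ES}. They show that the lens data of a homogeneous Hamiltonian determine it up to a canonical transformation, and that the travel times linearize to an X-ray transform. As they stress, when the Hamiltonian comes from a metric, the hard part is to replace the canonical transformation by a diffeomorphism of the base. On compact Riemannian manifolds of dimension $n\ge3$, this was done by Stefanov, Uhlmann and Vasy \cite{SUV}, near a strictly convex boundary point and then along a convex foliation. We do it when the boundary is at infinity.

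The question comes from the AdS/CFT correspondence, where renormalized lengths of geodesics are read from correlation functions on the boundary, see Porrati and Rabad\'an \cite{PR}. Its mathematical study was started by Graham, Guillarmou, Stefanov and Uhlmann \cite{GGSU}. They proved that the data determine the Taylor series of an asymptotically hyperbolic metric at infinity, and obtained rigidity results for real analytic metrics and for deformations of non-positively curved ones. Lefeuvre \cite{Lef} proved rigidity of negatively curved surfaces. In dimensions $n\ge3$, Eptaminitakis and Graham \cite{EG} proved local injectivity near infinity of the X-ray transform of functions; see also \cite{JV} for tensors on asymptotically conic spaces. We are not aware of a uniqueness theorem for the nonlinear problem for smooth asymptotically hyperbolic metrics when $n\ge3$. The obstacle is that two metrics with the same Taylor series need not agree in any collar. There is then no compact convex domain with known lens data to which \cite{SUV} could be applied.

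Our first result, Theorem~\ref{thm_loc}, removes this obstacle. The scattering relation of the short geodesics near a point at infinity determines the metric in a full neighborhood of that point. We assume no analyticity, symmetry or field equations, and nothing about the rest of the manifold. The signature is arbitrary, as long as the boundary metric is positive on some two-dimensional plane. The theorem therefore covers asymptotically anti-de Sitter spacetimes of dimension $n\ge4$. The second result, Theorem~\ref{thm_glob}, is global rigidity in the Riemannian case when one of the two metrics has a convex foliation.

As in Uhlmann and Vasy \cite{UV}, and in \cite{SUV,Vasy}, we use geodesics almost tangent to convex hypersurfaces, together with an exponential weight. We do not use the scattering calculus or an artificial boundary, however. The weighted estimate is proved by contradiction and rescaling, in the manner of \cite{Simon}. The limit is an X-ray transform over parabolas, whose injectivity follows from a classical moment argument, cf.\ \cite{Str}. The gauge is fixed by averaging the solution of the transport equation over the fibers. The nonlinear term is handled by interpolation, as in \cite{SU}, followed by an iteration in the large parameter.

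The method does not cover $n=2$, or $n=3$ in the Lorentzian case. It also does not remove the foliation condition from the global result. That condition is a true restriction, even for simple compact manifolds \cite{Amar,Lam}.

The paper is organized as follows. In section~\ref{sec_2}, we define the scattering relation and the travel times, and state the rigidity theorems. In section~\ref{sec_3}, we linearize the data and recover the Taylor series. The Carleman estimate is proved in section~\ref{sec_4}, and the rigidity theorems in section~\ref{sec_5}.

\section{The scattering relation and the travel times at infinity}\label{sec_2}

\subsection{Preliminaries}
Let $M$ be a smooth manifold with boundary, of dimension $n$. We call a pseudo-Riemannian metric $g$ on its interior \emph{asymptotically hyperbolic} if, for a boundary defining function $\rho$, the metric $\rho^2g$ extends smoothly and non-degenerately to $M$, and $|\d\rho|^2_{\rho^2g}=1$ on $\bo$. Lorentzian metrics of this kind are called asymptotically anti-de Sitter. Fix a metric $h_0$ in the conformal class of $\rho^2g|_{T\bo}$. It determines a product decomposition near $\bo$ in which
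\begin{equation}\label{nf}
g=\frac{\d x^2+h_{ab}(x,y)\,\d y^a\d y^b}{x^2},\qquad x\ge0,\qquad h|_{x=0}=h_0,
\end{equation}
with $h$ smooth, see \cite{GL,FG}. Two metrics with the same $h_0$ take this \emph{normal form} in the same coordinates, after one of them is pulled back by a diffeomorphism fixing $\bo$.

The Hamiltonian is $H=\frac12x^2(\xi_x^2+q)$, where $q=h^{ab}\eta_a\eta_b$. We work at the energy level $H=1/2$, i.e., with unit spacelike geodesics. Following \cite{GGSU}, set $\xi=x\xi_x$ and replace the arclength $t$ by $\sigma$, where $\d\sigma=x\,\d t$. The Hamiltonian system becomes
\begin{equation}\label{flow}
x'=\xi,\quad y'=xh^{-1}\eta,\quad \xi'=-xq-\tfrac12x^2\p_xq,\quad \eta'=-\tfrac12x\p_yq,
\end{equation}
on $\xi^2+x^2q=1$. This system is smooth up to $x=0$, and its orbits are transversal to $x=0$.

\begin{example}\label{ex}
Let $h$ be constant and $q>0$. Set $r=q^{-1/2}$ and $\omega=rh^{-1}\eta$. The orbit entering at $(y_-,\eta)$ is the semicircle
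\[
x=r\sin(\sigma/r),\qquad y=y_-+r(1-\cos(\sigma/r))\,\omega,\qquad 0\le\sigma\le\pi r.
\]
\end{example}

We will often use \emph{dilated coordinates} $(X,Y)$, given by $x=\delta X$, $y=y_1+\delta Y$. They preserve the form \eqref{nf}, with $h$ replaced by $h(\delta X,y_1+\delta Y)$. The latter tends to a constant in $C^\infty$ on bounded sets as $\delta\to0$. Suppose that $\eta$ is large and $h_0^{-1}\eta$ stays in a closed cone on which $h_0$ is positive. After a dilation with $\delta$ comparable to $r$, the orbit is then a small smooth perturbation of a semicircle, up to and including its endpoints. We call such geodesics \emph{short}.

\subsection{The scattering relation and the travel times}

\begin{definition}
Assume that the geodesic $\gamma$ with $(x,\xi,y,\eta)=(0,1,y_-,\eta_-)$ at $\sigma=0$ returns to the boundary, at $(0,-1,y_+,\eta_+)$. The \textbf{scattering relation} and the \textbf{renormalized travel time} are
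\[
S(y_-,\eta_-)=(y_+,\eta_+),\qquad L(y_-,\eta_-)=\lim_{\epsilon\to0}\big(\mathrm{length}(\gamma\setminus\{x\le\epsilon\})+2\log\epsilon\big).
\]
\end{definition}

For a symmetric tensor $f=f_{ab}(x,y)\,\d y^a\d y^b$, set
\begin{equation}\label{I}
\mathsf Xf(\gamma)=\int x^{-2}f(\dot\gamma,\dot\gamma)\,\d t=\int x\,f(h^{-1}\eta,h^{-1}\eta)\,\d\sigma .
\end{equation}
The next lemma is the analog at infinity of the variational formulas in \cite[Section~3]{ES}.

\begin{lemma}\label{lemma_V}
Let $h$ and $(y_-,\eta_-)$ depend smoothly on a parameter $\nu$, and let the corresponding geodesics $\gamma$ be short. Then
\begin{equation}\label{var}
\p_\nu L=\eta_+\cdot\p_\nu y_+-\eta_-\cdot\p_\nu y_-+\tfrac12\mathsf X(\p_\nu h)(\gamma).
\end{equation}
If the metric is fixed, this holds for all geodesics that return to the boundary.
\end{lemma}

\begin{proof}
Apply the first variation formula to $\gamma\setminus\{x\le\epsilon\}$. Its endpoints move on $x=\epsilon$, so the boundary terms are $\pm\eta\cdot\p_\nu y$. By the smoothness of \eqref{flow} and transversality, all terms converge as $\epsilon\to0$, locally uniformly in $\nu$.
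\end{proof}

In Example~\ref{ex}, $L=2\log(2r)$. By dilation and \eqref{var}, in general $L=2\log(2r)+o(1)$ as $\eta_-\to\infty$ along a ray, where $r$ is computed with $h_0$. Also, $\d L=\eta_+\cdot\d y_+-\eta_-\cdot\d y_-$. Thus, if two metrics have the same $h_0$, and $S=\tilde S$ on a ray going to infinity in a fiber of $T^*\bo$, then
\begin{equation}\label{LL}
L=\tilde L\quad\text{on that ray.}
\end{equation}

\subsection{Rigidity results}

\begin{theorem}[local rigidity at infinity]\label{thm_loc}
Let $g$ and $\tilde g$ be asymptotically hyperbolic metrics of any signature, in the normal form \eqref{nf} with the same $h_0$. Let $y_0\in\bo$, and let $\Pi\subset T_{y_0}\bo$ be a two-dimensional plane on which $h_0$ is positive definite. Assume that $S(y,\eta)=\tilde S(y,\eta)$ whenever $y$ is close to $y_0$, $\eta$ is large, and $h_0^{-1}\eta$ is in some conic neighborhood of $\Pi\setminus0$. Then $g=\tilde g$ in a neighborhood of $y_0$ in $M$.
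\end{theorem}

Such a plane exists if $g$ is Riemannian and $n\ge3$, or if $g$ is Lorentzian and $n\ge4$.

We say that a Riemannian metric satisfies the \emph{foliation condition} if near each compact subset of the interior there is a smooth function with nowhere vanishing differential, whose level sets are strictly convex as boundaries of its sublevel sets. This holds if the interior is simply connected and has no focal points, for example if it is simply connected with non-positive curvature. One can then take the distance from a point outside the compact set.

\begin{theorem}[global rigidity]\label{thm_glob}
Let $M$ be compact and connected, $n\ge3$. Let $g$ and $\tilde g$ be Riemannian asymptotically hyperbolic metrics on $M$ with the same $h_0$, and let $g$ satisfy the foliation condition. If $S$ and $\tilde S$ are defined and equal on all of $T^*\bo$, then $g=\Psi^*\tilde g$ for a diffeomorphism $\Psi$ of $M$ fixing $\bo$ pointwise.
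\end{theorem}

\begin{remark}
Short geodesics can be parameterized by their endpoints, since this is true in Example~\ref{ex}. By \eqref{var}, $L$ as a function of $(y_-,y_+)$ is then a generating function of $S$. Hence Theorem~\ref{thm_loc} holds with the renormalized distances between nearby boundary points as data. Similarly, if both metrics are simple in the sense of \cite{GGSU}, the data in Theorem~\ref{thm_glob} can be replaced by the renormalized boundary distance function.
\end{remark}

\begin{remark}
Theorem~\ref{thm_loc} is false for general Hamiltonians. One can compose $H$ with small canonical transformations, supported in the interior and accumulating at $y_0$, without changing $S$; cf.\ \cite[Section~5]{ES}. The proof uses the fact that $\tilde H-H$ is quadratic in the fibers.
\end{remark}

\section{Linearization of the travel times}\label{sec_3}

From now on, except in section~\ref{sec_52}, the assumptions of Theorem~\ref{thm_loc} are in force, $y_0=0$, and
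\[
h_*=h(0,0),\qquad f=\tilde h-h.
\]
Fix an open cone $\mathcal O=-\mathcal O\subset\R^{n-1}\setminus0$ containing $\Pi\setminus0$. We take it so narrow that its closure, with the origin removed, lies in the conic neighborhood in the theorem and in $\{h_*>0\}$. By \eqref{LL}, both $S$ and $L$ agree for short geodesics near $0$ with directions close to $\mathcal O$.

\begin{lemma}\label{lemma_Q}
Use dilated coordinates with $\delta$ and $|y_1|$ small. Let $\gamma$ be a geodesic of $g$ close to a unit semicircle, at a bounded distance from the origin, with direction in $\mathcal O$. Let $\mathcal T$ be the $\rho$-neighborhood of $\gamma$ in $\{X\ge0\}$, $\rho\le1$, and set $E=\sup_{\mathcal T}(|f|+|\p_{X,Y}f|)$. There is a uniform constant $C$ such that
\[
E\le\rho/C\quad\Longrightarrow\quad|\mathsf Xf(\gamma)|\le CE^2.
\]
\end{lemma}

\begin{proof}
Let $\gamma_\nu$, $0\le\nu\le1$, be the orbit for $h+\nu f$ with the same incoming data as $\gamma$. Denote the corresponding transform \eqref{I} by $\mathsf X_\nu$. As long as $\gamma_\nu\subset\mathcal T$, the $\nu$-derivative of the right-hand side of \eqref{flow} is $O(E)$ along it. So are the $\nu$-derivatives of the orbit and of its exit time. By continuity, $\gamma_\nu\subset\mathcal T$ for all $\nu$ if $E\le\rho/C$. The second formula in \eqref{I} now gives $\mathsf X_\nu f(\gamma_\nu)=\mathsf Xf(\gamma)+O(E^2)$. Integrate \eqref{var}, using $L(1)=L(0)$ and $y_+(1)=y_+(0)$:
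\[
0=\int_0^1\big(\eta_+(\nu)-\eta_+(0)\big)\cdot\p_\nu y_+\,\d\nu+\frac12\int_0^1\mathsf X_\nu f(\gamma_\nu)\,\d\nu .
\]
The first integral is $O(E^2)$.
\end{proof}

We call a tensor \emph{flat} if it is smooth for $x>0$ and all its derivatives are $O(x^\infty)$. In the Riemannian case, the next statement is in \cite{GGSU}.

\begin{proposition}\label{pr_jet}
The tensor $f$ is flat near $0$.
\end{proposition}

\begin{proof}
Fix a small neighborhood of $0$ in $\bo$. Assume that $f=x^jf_j(y)+O(x^{j+1})$ over it, which is true for $j=1$. Dilate at a point $y_1$ there. Then $f=\delta^j(X^jf_j(y_1)+O(\delta))$ in $C^1$. For a geodesic close to the unit semicircle with direction $\omega\in\mathcal O$, \eqref{I} and Lemma~\ref{lemma_Q} with $\rho=1$ give
\[
\delta^jf_j(y_1)(\omega,\omega)\int_0^\pi\sin^{j+1}\sigma\,\d\sigma+O(\delta^{j+1})=O(\delta^{2j}).
\]
Therefore $f_j(y_1)(\omega,\omega)=0$ for an open set of $\omega$, and $f_j=0$.
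\end{proof}

\section{The X-ray transform. A Carleman estimate at infinity}\label{sec_4}

\subsection{The weight and the parabolic scaling}
For $\tau\ge1$, $N$ large and $c>0$ small, set
\[
\phi=x+|y|^2,\qquad \psi=-\tau\phi-N\log x,\qquad D_c=\{x>0,\ \phi<c\},
\]
\[
\lambda=\tau x+N,\qquad \beta=2\tau xy/\lambda .
\]
Then $\lambda\ge N$ and $|\beta|\le2|y|$. We use the coframe
\[
\vartheta^0=\d\psi=-\frac\lambda x(\d x+\beta\cdot\d y),\qquad\vartheta^a=\frac{\sqrt\lambda}{x}\,\d y^a,
\]
and its dual frame
\begin{equation}\label{frame}
e_0=-\frac x\lambda\p_x,\qquad e_a=\frac{x}{\sqrt\lambda}(\p_{y^a}-\beta_a\p_x).
\end{equation}
A vector is identified with its components $\theta=(\theta^0,\theta')$ in this frame. For a tensor $F$, we let $|F|_j(z)$ be the sum of the absolute values of its frame components and of their derivatives along the frame up to order $j$. The notation $|f|$ stays reserved for the norm of the matrix $(f_{ab})$.

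Given $z=(x_z,y_z)\in D_{4c}$, take dilated coordinates with $\delta=x_z$ and $y_1=y_z$, so that $z=(1,0)$. Freeze $\lambda$ and $\beta$ at $z$, and introduce the \emph{scaled coordinates}
\[
s=\lambda(1-X-\beta\cdot Y),\qquad w=\sqrt\lambda\,Y .
\]
A direct computation gives
\begin{equation}\label{psi}
\psi-\psi(z)=\psi_1+N(X-1-\log X),\qquad\text{where}\quad\psi_1=s-\tau x_z^2|Y|^2 .
\end{equation}

Fix an even function $0\le\chi\in C_0^\infty(\R\times\mathcal O)$ which is positive on $\{0\}\times\{\theta'\in\Pi:|\theta'|=1\}$, and set $\Theta=\supp\chi$. Let $\gamma_{z,\theta}(t)$ be the affinely parameterized geodesic of $g$ issued from $z$ with velocity $\theta$.

\begin{lemma}\label{lemma_geo}
The following holds uniformly in $\tau\ge1$ and $z\in D_{4c}$.

\textup{(a)} Let $N\to\infty$ and $c\to0$. In the scaled coordinates, $\psi-\psi(z)\to s$ and $(\vartheta^0,\vartheta')\to(\d s,\d w)$, and the Christoffel symbols of $g$ tend to those of the system
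\begin{equation}\label{model}
\ddot s=h_*(\dot w,\dot w),\qquad\ddot w=0 .
\end{equation}
The convergence is in $C^\infty$ on bounded sets.

\textup{(b)} Let $N$ be large, $c$ small, and $\theta\in\Theta$. Then $\gamma=\gamma_{z,\theta}$ is short, it lies in $\{\phi\le\frac65\phi(z)\}$, and for all $t\in\R$,
\begin{equation}\label{growth}
\psi_1(\gamma(t))\ge c_1\min(t^2,\lambda)-C,\quad|\dot\gamma(t)|_0\le C(1+|t|),\quad X(\gamma(t))\le Ce^{-c_1|t|/\sqrt\lambda},
\end{equation}
with some $c_1>0$. In particular, for every $K$ and all large $N\ge K$,
\begin{equation}\label{decay}
e^{\psi(z)-\psi(\gamma(t))}\le C_K\,e^{-c_1\min(t^2,\lambda)}X(\gamma(t))^K .
\end{equation}
\end{lemma}

\begin{proof}
We have $X-1=-s/\lambda-\beta\cdot w/\sqrt\lambda$, $N\le\lambda$ and $\tau x_z\le\lambda$. The first two limits in (a) now follow from \eqref{psi}. In the dilated coordinates, the geodesic equations are
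\begin{equation}\label{geo}
\ddot X=\frac{\dot X^2-h(\dot Y,\dot Y)}{X}+\dots,\qquad\ddot Y=\frac{2\dot X\dot Y}{X}+\dots,
\end{equation}
where the dots are quadratic forms in the velocity with coefficients $O(x_z)$ in $C^\infty$. Substitute $\dot Y=\dot w/\sqrt\lambda$ and $\dot X=-\dot s/\lambda-\beta\cdot\dot w/\sqrt\lambda$ to get the third limit.

In (b), the initial velocity in the dilated coordinates is $\lambda^{-1/2}(-\beta\cdot\theta'-\lambda^{-1/2}\theta^0,\theta')$. It is almost horizontal. Hence $\gamma$ is close to a unit semicircle with apex at $z$, and its speed is comparable to $\lambda^{-1/2}$. This gives $X\le1+o(1)$ and $|Y|\le C$, and so the bound on $\phi$. It also gives the last bound in \eqref{growth}.

Fix a small $\delta_0>0$. For $|t|\le\delta_0\sqrt\lambda$, \eqref{geo} shows that $\ddot s\ge c_1$, while $s(0)=0$ and $\dot s(0)=\theta^0$. For $|t|\ge\delta_0\sqrt\lambda$, we have $s\ge c_1\lambda$ by comparison with the semicircle. Since $\tau x_z^2|Y|^2\le Cx_z\min(t^2,\lambda)$, the first bound follows, with a smaller $c_1$. Next, $\vartheta'(\dot\gamma)=O(1)$ and $\vartheta^0(\dot\gamma)=O(\sqrt\lambda)$ for all $t$. For $|t|\le\delta_0\sqrt\lambda$, the derivative of $\vartheta^0(\dot\gamma)=\d\psi/\d t$ is bounded. This proves the second bound. Finally, \eqref{decay} follows from \eqref{psi}, \eqref{growth} and $X-1-\log X\ge0$.
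\end{proof}

\subsection{Fixing the gauge}
For a flat symmetric two-tensor $F$ and $\theta\in\Theta$, set
\[
u_F(z,\theta)=-\int_0^\infty F(\dot\gamma_{z,\theta},\dot\gamma_{z,\theta})\,\d t,\qquad
IF(z,\theta)=\int_{-\infty}^\infty F(\dot\gamma_{z,\theta},\dot\gamma_{z,\theta})\,\d t .
\]
If $F=x^{-2}f$, then $IF$ is $\mathsf Xf$ multiplied by the speed of the geodesic. We write $|IF|_j(z)$ for the supremum over $\theta\in\Theta$ of $|IF(\cdot,\theta)|_j(z)$. Define a two-tensor and a one-form by their frame components:
\[
AF=\int\chi(\theta)\,\theta\otimes\theta\;u_F\,\d\theta,\qquad
BF=\Lambda^{-1}\int\chi(\theta)\,\theta\;u_F\,\d\theta,\qquad\Lambda=\int\chi(\theta)\,\theta\otimes\theta\,\d\theta .
\]
Since $\chi$ is even, $AF=-\frac12\int\chi\,\theta\otimes\theta\,IF\,\d\theta$. Let $\ds$ be the symmetric differential of $g$. For a flat one-form $v$, we have $u_{\ds v}=v(\theta)$. Therefore $I\ds v=0$ and $B\ds v=v$. Setting
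\begin{equation}\label{Fprime}
F'=F-\ds BF,\qquad\text{we get}\qquad IF'=IF,\quad BF'=0 .
\end{equation}
If $F$ is given on $D_{5c}$, then $F'$ is defined on $D_{4c}$, and the last two identities hold on $D_{3c}$. The geodesics involved are orbits of the smooth system \eqref{flow} and lie in $\{x\le2x_z\}$. The frame depends on $\tau$ with polynomial bounds. Hence $BF$ and $F'$ are flat, and for fixed $F$ and $N$, there are $C$, $K$ such that
\begin{equation}\label{crude}
x^{-N}|F'|_2\le C\tau^K\quad\text{on }D_{3c}.
\end{equation}

From now on $k=n+5$, and $\mathcal B_R$ is the ball of radius $R$ centered at $z$ in the scaled coordinates.

\begin{lemma}\label{lemma_reg}
For every $R$ there is $C$ such that the following holds for $N$ large, $c$ small, $\tau\ge1$ and $z\in D_c$. If $F$ is flat and $|F|_0\le e^{\psi(z)-\psi}$ on $D_{3c}$, then
\[
\|F\|_{C^3(\mathcal B_R)}\le C\big(1+\|AF\|_{C^k(\mathcal B_{R+1})}+\|BF\|_{C^k(\mathcal B_{R+1})}\big).
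\]
\end{lemma}

\begin{proof}
Each component of $A$ and $B$ has the form
\begin{equation}\label{T}
\int p(\theta)\int_0^\infty F(\dot\gamma_{z,\theta},\dot\gamma_{z,\theta})\,\d t\,\d\theta=\int\kappa(V)\,F(W,W)\,\d V,
\end{equation}
with $p$ smooth and supported in $\Theta$. Here we substituted $V=t\theta$, and $W=\dot\gamma_{z,V}(1)$ is a vector at $z'=\gamma_{z,V}(1)$. The function $\kappa(V)=\int_0^\infty p(V/t)\,t^{-n-2}\,\d t$ is smooth for $V\ne0$ and homogeneous of degree $-n-1$. We split \eqref{T} into three parts by smooth cutoffs in $|V|$, and use $z'$ as the variable of integration.

\emph{Small $V$.} By Lemma~\ref{lemma_geo}(a), the exponential maps converge smoothly in the scaled coordinates, and $W=V+O(|V|^2)$. Thus this part is a classical pseudo-differential operator of order $-1$, with uniformly bounded seminorms. Its principal symbol, applied to a constant tensor $\hat F$, is
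\[
\int p(\theta)\,\hat F(\theta,\theta)\Big(\pi\delta(\zeta\cdot\theta)+\mathrm{p.v.}\frac{\i}{\zeta\cdot\theta}\Big)\d\theta .
\]
By parity, only the first term contributes to $A$, and only the second one to $B$. We claim that the joint symbol is injective. Let $\zeta\ne0$, and let $\hat F$ be in its kernel. Pairing the symbol of $A$ with the conjugate of $\hat F$, we get $\hat F(\theta,\theta)=0$ on $\zeta^\perp\cap\{\chi>0\}$. This set is open in $\zeta^\perp$. It is not empty, because $\Pi$ contains a unit vector $\theta'$ with $\zeta\cdot(0,\theta')=0$. Hence $\hat F(\theta,\theta)=(\zeta\cdot\theta)(a\cdot\theta)$ for some $a$. The symbol of $B$ maps this tensor to $-\i a$, so $a=0$, and the claim follows.

A left parametrix now bounds the $H^{k-1}(\mathcal B_R)$ norm of $F$ by the $H^k(\mathcal B_{R+1})$ norms of these parts of $AF$ and $BF$, and the $L^2(\mathcal B_{R+2})$ norm of $F$. We have $H^{k-1}\subset C^3$. It remains to show that the other two parts are bounded in $C^k(\mathcal B_{R+1})$. Since $\psi$ varies by a bounded amount on that ball, and the ball lies in $D_{2c}$, it is enough to bound their frame derivatives at the center of the coordinates, for any center in $D_{2c}$.

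\emph{The range $1/C\le|V|\le\delta_0\sqrt\lambda$, with $\delta_0$ small.} Let $Z$, $Z'$ be the dilated coordinates of $z$, $z'$. Then $|Z'-Z|\le C|V|/\sqrt\lambda$. In these coordinates, the initial and the final velocity are uniformly smooth functions of $(Z,Z')$, both of the form $Z'-Z+O(|Z'-Z|^2)$. The functions $\beta$ and $\log\lambda$ are uniformly smooth as well.

Passing to the frame components $V$ and $W$ costs a factor $\lambda$ for the zeroth component, and $\sqrt\lambda$ for the others. A derivative in $z$ along $e_0$ gains $\lambda^{-1}$, and one along $e_a$ gains $\lambda^{-1/2}$. The only case in which the gain does not offset the cost is a single derivative of a zeroth component along $e_a$. In that case, the linear term $Z'-Z$ contributes $\vartheta^0|_z(e_a|_z)=0$ for $V$, and $\vartheta^0|_{z'}(e_a|_z)=O(\sqrt\lambda|Z'-Z|)$ for $W$. The remaining terms are $O(1+|V|)$. Thus all frame derivatives of $V$ and $W$ in $z$, with $z'$ fixed, are $O(1+|V|)$.

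The logarithmic derivatives of the Jacobian of $z'\mapsto V$ are bounded. Therefore each derivative of this part is at most $C\int(1+|V|)^C|F|_0(z')\,\d V$, over the relevant set of $V$. This is bounded by \eqref{decay}.

\emph{The range $|V|\ge\delta_0\sqrt\lambda/2$.} Parameterize $Z'$ by the unit initial direction and by $\sigma$, which is now bounded away from zero. For constant $h$, this map is a diffeomorphism onto its image, up to $X'=0$. Indeed, for $Z=(1,0)$ we have $Y'=\ell\omega$ with $h_*(\omega,\omega)=1$ and $\ell>0$, and the center of the semicircle is at $(X'^2+\ell^2-1)/(2\ell)$ along $\omega$. By compactness, the same is true in our case, with a uniformly smooth inverse. The arclength $\int\d\sigma/X$, the frames and the cutoffs have derivatives bounded by powers of $\lambda/X'$. Hence the derivatives up to order $k$ of the kernel with respect to $\d Z'$ are $O((\lambda/X')^K)$, for some fixed $K$. By \eqref{decay}, $|F|_0(z')\le Ce^{-c_2\lambda}X'^K$ here, with $c_2>0$. So this part is bounded too.
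\end{proof}

\subsection{The model problem}
The operators $I$, $B$ and $\ds$ make sense for the system \eqref{model} on $\R^n$, with the coordinate frame. They commute with translations. On the geodesics with $\dot w\in\mathcal O$, the coordinate $s$ grows quadratically, so $I$ and $B$ act on tensors of size $O(e^{-s})$.

\begin{lemma}\label{lemma_L}
Let $F$ be a continuous symmetric two-tensor on $\R^n$ with $|F|_0\le Ce^{-s}$. Assume that $IF=0$ on $\R^n\times\Theta$ and $BF=0$, for the system \eqref{model}. Then $F=0$.
\end{lemma}

\begin{proof}
After a convolution with a test function, we may assume that all derivatives of $F$ are $O(e^{-s})$. Integrating from $s=+\infty$, solve
\[
\p_sv_s=F_{ss},\qquad\p_sv_a+\p_av_s=2F_{sa}.
\]
Then $v$ and $F_1=F-\ds v$ satisfy the same bounds, $F_1$ has only $\d w$ components, and $IF_1=0$.

Let $\omega$ be close to $\Pi$, with $h_*(\omega,\omega)=1$. Fix $w_0$, and set $G(s,t)=F_1(s,w_0+t\omega)(\omega,\omega)$. For all $a,b\in\R$, the curve $(a+bt+t^2/2,\,w_0+t\omega)$ solves \eqref{model} and has velocity $(0,\omega)$ at $t=-b$. Therefore
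\[
\int G(a+bt+t^2/2,t)\,\d t=0 .
\]
Differentiate $j$ times in $b$ at $b=0$. We get that $\int t^jG(a+t^2/2,t)\,\d t$ is a polynomial in $a$. It is $O(e^{-a})$, so it vanishes. Thus the function $t\mapsto G(a+t^2/2,t)$, which has Gaussian decay, has vanishing moments, and so $G=0$. This holds for an open set of directions $\omega$, hence $F_1=0$. Finally, $v=B\ds v=BF=0$.
\end{proof}

\subsection{The estimate}

\begin{theorem}[Carleman estimate]\label{thm_C}
Let $N$ be large enough and $c$ small enough. Let $f=f_{ab}\,\d y^a\d y^b$ be any flat symmetric tensor near $\overline{D_{5c}}$, and $F=x^{-2}f$. There are $C$ and $K$, depending on $f$, $N$ and $c$, such that for all $\tau\ge1$,
\begin{equation}\label{carl}
\sup_{D_{3c}}e^\psi|f|\le C\tau^K\Big(\sup_{D_{2c}}e^\psi|IF|_k+e^{-\tau c}\Big).
\end{equation}
\end{theorem}

\begin{proof}
Let $F'$ be as in \eqref{Fprime}, and set $Q=\sup_{D_{3c}}e^\psi|F'|_2$, which is finite by \eqref{crude}. We first show that for $N$ large and $c$ small,
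\begin{equation}\label{Qest}
Q\le C_0\sup_{D_{2c}}e^\psi|IF|_k+2\sup_{D_{3c}\setminus D_c}e^\psi|F'|_2,
\end{equation}
with $C_0$ independent of $F$, $\tau$, $N$ and $c$.

If not, then \eqref{Qest} fails with $C_0=j$ for some $F_j$, $\tau_j$, and $N_j\to\infty$, $c_j\to0$. There are then points $z_j\in D_{c_j}$ with $e^{\psi}|F_j'|_2\ge Q_j/2$ at $z_j$. Multiply $F_j$ by a constant so that $Q_j=e^{\psi(z_j)}$, and pass to the scaled coordinates at $z_j$. We have
\[
|F_j'|_2(z_j)\ge\tfrac12,\qquad|F_j'|_2\le e^{\psi(z_j)-\psi}\ \text{ on }D_{3c_j},\qquad BF'_j=0 .
\]
Moreover, $IF_j'$ and $AF_j'$ tend to zero in $C^k$ on each ball $\mathcal B_R$. By Lemma~\ref{lemma_reg}, a subsequence of $F_j'$ converges in $C^2_{\rm loc}$ to some $F_\infty\ne0$, with $|F_\infty|_0\le e^{-s}$. By \eqref{growth} and \eqref{decay}, the tails of the integrals over the geodesics are uniformly small. Using Lemma~\ref{lemma_geo}(a), we can therefore pass to the limit, and get $IF_\infty=0$ and $BF_\infty=0$ for the model. This contradicts Lemma~\ref{lemma_L} and proves \eqref{Qest}.

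Now fix $N$ and $c$. By \eqref{crude}, the last term in \eqref{Qest} is $O(\tau^Ke^{-\tau c})$. It remains to estimate $f$ by $Q$. We use the frame $E_0=x\p_x$, $E_a=x\p_{y^a}$, in which the Christoffel symbols are bounded together with their derivatives along the frame. By \eqref{frame}, the components of $F'$ in this frame, and their derivatives up to order two, are $O(\tau^4Qe^{-\psi})$. Let $v=BF$. Since $F(E_0,\cdot)=0$, we have $\ds v(E_0,\cdot)=-F'(E_0,\cdot)$. This reads
\[
x\p_xv_0=-F'_{00},\qquad x\p_xv_a+E_av_0+b_a^bv_b=-2F'_{0a},
\]
with smooth coefficients $b_a^b$. Apply $E_b$ twice to the first equation and once to the second. The vector $\mathbf v=(v_0,E_av_0,E_aE_bv_0,v_a,E_bv_a)$ is flat, and it satisfies
\[
|x\p_x\mathbf v|\le C_1|\mathbf v|+C\tau^4Qe^{-\psi},
\]
with $C_1$ independent of $N$ and $\tau$. For $x'<x$, we have $e^{-\psi(x',y)}\le(x'/x)^Ne^{-\psi(x,y)}$. If $N>C_1+1$, Gronwall's inequality from $x=0$ gives $|\mathbf v|\le C\tau^4Qe^{-\psi}$ on $D_{3c}$. The same bound follows for $f_{ab}=(F'+\ds v)(E_a,E_b)$.
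\end{proof}

\begin{remark}
If $IF=0$, let $\tau\to\infty$ in \eqref{carl} to get $f=0$ in $D_c$. This is local injectivity of the X-ray transform near infinity, on flat two-tensors in the normal gauge. The plane $\Pi$ was needed only for the ellipticity in Lemma~\ref{lemma_reg}. Lemma~\ref{lemma_L} needs no more than one spacelike direction and its neighbors.
\end{remark}

\section{Rigidity}\label{sec_5}

\subsection{Local rigidity}
We return to $f=\tilde h-h$, which is flat by Proposition~\ref{pr_jet}, and set $F=x^{-2}f$. Fix $N$ large and $c$ small. Constants may depend on them from now on, and $\lambda\le C\tau$. Set
\[
\mu(\tau)=\sup_{D_{3c}}e^{-\tau\phi}x^{-N}|f| .
\]
We will use a standard interpolation inequality. Let a function have bounded $C^l$ norm on a ball of radius $\rho\le1$, or on the intersection of such a ball with a half-space containing its center. If its absolute value is at most $\varepsilon\le1$ there, then its derivatives of order $j<l$ are $O(\rho^{-j}\varepsilon^{1-j/l})$.

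\begin{lemma}\label{lemma_N}
There are $C$ and $K$ such that for $\tau\ge2$,
\[
\sup_{D_{2c}}e^\psi|IF|_k\le C\tau^K\mu(2\tau/3)^{3/2}.
\]
\end{lemma}

\begin{proof}
Fix $z\in D_{2c}$ and $\theta\in\Theta$, and work in the dilated coordinates at $z$. Set
\[
\varepsilon=\mu(2\tau/3)\,e^{-2\psi(z)/3}.
\]
We need to show that $|IF|_k(z)\le C\tau^K\varepsilon^{3/2}$. In these coordinates, $f$ is bounded in every $C^l$. By \eqref{I}, so is $\mathsf Xf$, as a function of an initial point near $z$ and of a unit direction. We may therefore assume that $\varepsilon\le1$.

Let $\mathcal G$ be the set of geodesics whose initial point and unit direction are within $1/\lambda$ of those of $\gamma_{z,\theta}$. They stay within $C_2/\lambda$ of $\gamma_{z,\theta}$, with $C_2$ independent of $N$. Let $\mathcal N$ be the $(C_2+2)/\lambda$-neighborhood of $\gamma_{z,\theta}$ in $\{X>0\}$. By Lemma~\ref{lemma_geo}(b), $\mathcal N\subset D_{3c}$ when $N$ is large. The gradient of $\psi_1$ is $O(\lambda)$, so \eqref{psi} and \eqref{growth} give $\psi\ge\psi(z)-C$ on $\mathcal N$. Since $x\le1$, we get
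\[
|f|\le\mu(2\tau/3)\,e^{2\tau\phi/3}x^N\le\mu(2\tau/3)\,e^{-2\psi/3}\le C\varepsilon\quad\text{on }\mathcal N .
\]
By interpolation, $E\le C\lambda\varepsilon^{9/10}$ in Lemma~\ref{lemma_Q}, for every $\gamma\in\mathcal G$ and $\rho=1/\lambda$. If that lemma applies, then $|\mathsf Xf(\gamma)|\le C\lambda^2\varepsilon^{9/5}$. If it does not, then $\lambda^2\varepsilon^{9/10}\ge1/C$, and we use that $\mathsf Xf$ is bounded. In both cases,
\[
|\mathsf Xf|\le C\lambda^4\varepsilon^{9/5}\quad\text{on }\mathcal G .
\]
Interpolate once more, in the initial point and the direction, with $l=6k$. The derivatives of $\mathsf Xf$ up to order $k$ at $\gamma_{z,\theta}$ are then $O(\lambda^K\varepsilon^{3/2})$. The same follows for the frame derivatives of $IF(\cdot,\theta)$ at $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_loc}]
Theorem~\ref{thm_C} and Lemma~\ref{lemma_N} give
\begin{equation}\label{rec}
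\mu(\tau)\le C\tau^K\big(\mu(2\tau/3)^{3/2}+e^{-\tau c}\big).
\end{equation}
We show that $f=0$ in $D_c$. Assume the contrary. Let $c_*\in[0,c)$ be the infimum of $\phi$ on $\{f\ne0\}\cap D_{3c}$, and set $\mu_*(\tau)=e^{\tau c_*}\mu(\tau)$. By the definition of $c_*$,
\begin{equation}\label{low}
\liminf_{\tau\to\infty}\tau^{-1}\log\mu_*(\tau)\ge0 .
\end{equation}
On the other hand, $x^{-N}f$ is smooth, and it vanishes to infinite order both on $\{x=0\}$ and on $\{\phi\le c_*\}$. From any point with $\phi>c_*$, we reach one of these sets by decreasing $x$ by at most $\phi-c_*$. Taylor's formula gives $x^{-N}|f|\le C_j(\phi-c_*)^j$ there, for every $j$. Hence
\begin{equation}\label{up}
\mu_*(\tau)=O(\tau^{-\infty}).
\end{equation}

Multiply \eqref{rec} by $e^{\tau c_*}$. The last term becomes $C\tau^Ke^{-\tau(c-c_*)}$, and by \eqref{low} it can be absorbed by the left-hand side for large $\tau$. Thus $\mu_*(\tau)\le\tau^{K+1}\mu_*(2\tau/3)^{3/2}$ for large $\tau$. Set $P(\tau)=\tau^{2K+3}\mu_*(\tau)$. Then
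\[
P(\tau)\le P(2\tau/3)^{3/2}\qquad\text{for all large }\tau .
\]
By \eqref{up}, we can choose $\tau_0$ in that range with $P(\tau_0)\le1/e$. By induction, $P(\tau)\le e^{-\tau/\tau_0}$ for $\tau=(3/2)^j\tau_0$, $j\ge0$. This contradicts \eqref{low}.
\end{proof}

\subsection{Global rigidity}\label{sec_52}
We use the following result of Stefanov, Uhlmann and Vasy \cite[Theorem~1.4]{SUV}. Let $(M_1,g)$ be a compact Riemannian manifold with strictly convex boundary, of dimension at least three. Assume that it carries a smooth function with nowhere vanishing differential, whose level sets are strictly convex as boundaries of its sublevel sets. Then every metric on $M_1$ with the same lens data as $g$ is isometric to $g$, by a diffeomorphism fixing $\p M_1$ pointwise.

\begin{proof}[Proof of Theorem~\ref{thm_glob}]
After pulling $\tilde g$ back by a diffeomorphism fixing $\bo$, we may assume that both metrics have the form \eqref{nf} in the same collar. Theorem~\ref{thm_loc} applies at every point of $\bo$. By compactness, $g=\tilde g$ on $\{x\le2x_1\}$ for some $x_1>0$. Take $x_1$ so small that $\xi'\le-xq/2$ there, see \eqref{flow}. Then $M_1=M\setminus\{x<x_1\}$ has strictly convex boundary, and a geodesic leaving $M_1$ goes to $\bo$ without returning.

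Follow a geodesic entering $M_1$ backwards to $\bo$. Its incoming data at infinity are the same for both metrics. Since $S=\tilde S$, so are its outgoing data. Following the geodesic backwards from those, in the collar where the metrics agree, we get the same exit point and direction on $\p M_1$. By \eqref{LL}, $L=\tilde L$ on $T^*\bo$. Subtracting the two common pieces in the collar, we get the same travel time in $M_1$. Thus $g$ and $\tilde g$ have the same lens data on $M_1$.

By the theorem quoted above, $g=\Psi^*\tilde g$ on $M_1$, with $\Psi$ fixing $\p M_1$. Such a $\Psi$ maps the normal geodesics of $g$ to those of $\tilde g$, and these coincide near $\p M_1$. Therefore $\Psi$ is the identity near $\p M_1$, and we extend it by the identity to $M$.
\end{proof}

\end{document}
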